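\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\cc}{\mathfrak{c}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\St}{\mathcal{S}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Large spaces in which injective operators are surjective]{Large indecomposable Banach spaces in which every injective operator is surjective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every infinite cardinal $\kappa=\kappa^\omega$ we construct, in ZFC, an indecomposable Banach space $C(K)$ of density $\kappa$ on which all injective operators are surjective and all operators are weak multiplications. Every Banach space which does not have $\ell_\infty$ as a quotient embeds isometrically into one of these spaces.
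\end{abstract}

\maketitle

\section{Introduction}

Since the work of Gowers and Maurey \cite{gowers, gowersmaurey} it has been known that an infinite dimensional Banach space may fail to be isomorphic to any of its proper subspaces, and that it may be indecomposable, that is, not a direct sum of two infinite dimensional closed subspaces. Spaces of continuous functions with these properties were found by Koszmider \cite{few}; see also \cite{plebanek}. Avil\'es and Koszmider \cite{AK} went further and obtained an infinite dimensional space $C(K)$ on which every injective operator is surjective. Their space has density $\cc$ and many decompositions, since $K$ is totally disconnected. We prove the following, with no additional set-theoretic axioms. The terminology is recalled in Section 2.

\begin{theorem}\label{main}
Let $\kappa$ be an infinite cardinal with $\kappa^\omega=\kappa$. Let $Y$ be a Banach space of density less than $\kappa$ which does not have $\ell_\infty$ as a quotient, for instance $Y=\{0\}$. There is a connected compact almost $P$-space $K$ of weight $\kappa$ such that:
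\begin{enumerate}
\item every operator on $C(K)$ which is injective, or has dense range, is an isomorphism onto $C(K)$;
\item every operator on $C(K)$ is a weak multiplication;
\item $C(K)$ is indecomposable;
\item $C(K)$ contains $Y$ isometrically, and $K$ maps continuously onto $[0,1]^\kappa$.
\end{enumerate}
Moreover, there is a family of $2^\kappa$ such spaces $C(K)$ such that every operator between two distinct members is weakly compact and not injective.
\end{theorem}

Avil\'es and Koszmider asked whether ZFC provides an almost $P$-space $K$ as in their paper for which all operators are weak multiplications, and not merely weak multipliers \cite[after Proposition 2.7]{AK}. Theorem \ref{main} provides a connected one, already of weight $\cc$.

For large $\kappa$ the theorem settles in ZFC the question of Argyros whether the densities of indecomposable Banach spaces are bounded. A consistent example of density above $\cc$ appeared in \cite{large}. Koszmider, Shelah and \'Swi\c{e}tek \cite{KSS} obtained arbitrarily large ones from the generalized continuum hypothesis and left open whether that hypothesis can be removed. Their compact spaces satisfy the countable chain condition, so by \cite[2.3, 2.4]{AK} their Banach spaces fail (1). Finally, Koszmider and Silber \cite{KS} embedded into an indecomposable space every Banach space of density at most $\cc$ without $\ell_\infty$ as a quotient. Theorem \ref{main} removes the restriction on the density, so it covers, for example, all reflexive spaces and all spaces $c_0(\Gamma)$.

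The space $K$ is defined inside a product by rules, each of which prescribes one coordinate on an open set and leaves it free elsewhere. Several ingredients have earlier sources. The passage from few operators to the surjectivity of injective operators through almost $P$-spaces is the idea of \cite{AK}. Excluding operators by separating some sequences and not others goes back to \cite{haydon, few}, and cutting a disjoint sequence by functions of new coordinates is taken from \cite{KSS}. Our use of a tree and of stationary sets is modelled on Shelah's black box (see \cite{cornergobel}), which is mentioned in \cite{KSS} as a possible tool. Two further steps make this work in ZFC. Lemma \ref{patterns} fixes in advance $\cc$ separation patterns which serve for all $\kappa$, and a doubling argument in Proposition \ref{doubling} replaces the countable chain condition.

The assumption on $\kappa$ cannot be weakened in Theorem \ref{main}:

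\begin{proposition}\label{necessity}
Let $K$ be an infinite compact space of weight $\kappa$ such that every injective operator on $C(K)$ is surjective. Then $\kappa\geq\cc$ and $\cf\kappa>\omega$. If $K$ maps continuously onto $[0,1]^\kappa$, then $\kappa^\omega=\kappa$.
\end{proposition}

\begin{proof}
There is no complemented copy of $c_0$ in $C(K)$, since $c_0$ has injective operators which are not onto. By \cite{cembranos} this implies that weak$^*$ null sequences in $C(K)^*$ are weakly null. In particular $K$ has no nontrivial convergent sequence, so it is not scattered and maps onto $[0,1]$. By \cite[Proposition 2.3]{AK} all nonempty $G_\delta$ subsets of $K$ have nonempty interior. This applies to the fibres of the map, so $\kappa\geq\cc$.

If $\cf\kappa=\omega$, take an increasing sequence of subspaces $X_n$ of densities less than $\kappa$ whose union is dense in $C(K)$. No $X_n$ separates the points of $K$, so there are $x_n\neq y_n$ such that $\delta_{x_n}-\delta_{y_n}$ annihilates $X_n$. This sequence is weak$^*$ null, but not weakly null by the Schur property of $\ell_1(K)$, a contradiction.

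Suppose that $\kappa<\kappa^\omega$ and that $\pi:K\to[0,1]^\Gamma$ is a continuous surjection, where $\Gamma$ is the tree $\kappa^{<\omega}$. Let $m$ be the product of Lebesgue measures, and let $\mu$ be an extreme point of the set of Radon probabilities on $K$ with image $m$. Then $L_1(\mu)=\{h\circ\pi:h\in L_1(m)\}$ (see \cite{douglas}). Indeed, otherwise some nonzero $\psi$ with $|\psi|\leq1$ annihilates this closed subspace, and the measures $(1\pm\psi)\mu$ contradict extremality. Thus each $f\in C(K)$ is $\mu$-almost everywhere a function of a countable set $\Gamma_f$ of coordinates of $\pi$. A countable subset of $\Gamma$ has infinite intersection with at most $\cc$ branches. Hence some branch $\{\gamma_n:n\geq 1\}$ has finite intersection with $\Gamma_f$ for all $f$ in a dense subset of $C(K)$. Put $\psi_n(x)=n1_{[0,1/n]}(\pi(x)(\gamma_n))-1$. Then $\|\psi_n\|_1\leq2$, and by independence $\int f\psi_n\,d\mu=0$ for each $f$ in the dense set and all large $n$. So $(\psi_n\mu)$ is weak$^*$ null. It is not weakly null, because $(\psi_n)$ is not uniformly integrable, a contradiction.
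\end{proof}

Under the singular cardinal hypothesis, $\kappa\geq\cc$ and $\cf\kappa>\omega$ imply $\kappa^\omega=\kappa$ \cite[Theorem 5.22]{jech}. In that case the cardinals of Theorem \ref{main} are exactly the densities of infinite dimensional spaces $C(K)$ on which all injective operators are surjective. We do not know whether this description holds in ZFC, nor which other densities occur for spaces not of the form $C(K)$. Some hypothesis on $Y$ is also needed, since a space containing $\ell_\infty$ fails both (1) and (3). We do not settle whether it is enough that $Y$ contain no copy of $\ell_\infty$; for (3) this question is discussed in \cite{KS}.

\section{Connected almost $P$-spaces and weak multiplications}

Banach spaces are real, operators are bounded and linear, compact spaces are Hausdorff, and $\N=\{0,1,\dots\}$. Functions $f,g$ are disjoint if $fg=0$. We shall use the fact that an operator $S$ defined on $C(K)$ is weakly compact if and only if $\|Sf_n\|\to0$ for every bounded pairwise disjoint sequence $(f_n)$ \cite[Section VI.2]{diesteluhl}. For $g\in C(K)$ we write $T_g(f)=gf$.

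\begin{definition}
A compact space $K$ is an almost $P$-space if each of its nonempty $G_\delta$ subsets has nonempty interior. An operator $T$ on $C(K)$ is a weak multiplication if $T=T_g+S$ with $g\in C(K)$ and $S$ weakly compact. It is a weak multiplier if $(Tf_n)(x_n)\to0$ whenever $(f_n)$ is bounded and pairwise disjoint and $f_n(x_n)=0$ for all $n$.
\end{definition}

By \cite[2.1, 2.2]{few} this notion of a weak multiplier is equivalent to the one used in \cite{AK}. We need the following results of Koszmider.

\begin{theorem}[{\cite[2.4, 2.7]{few}}]\label{quoted}
Suppose that all operators on $C(K)$ are weak multipliers. Then $K$ has no nontrivial convergent sequences. If in addition, for each $p\in K$, every bounded continuous function on $K\setminus\{p\}$ extends continuously to $K$, then all operators on $C(K)$ are weak multiplications.
\end{theorem}

The next two statements adapt \cite[2.4--2.7]{AK} to connected spaces. The argument for indecomposability is that of \cite{few}.

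\begin{lemma}\label{kernel}
Let $K$ be an infinite connected compact almost $P$-space and let $S$ be a weakly compact operator from $C(K)$ into a Banach space. Every nonempty open $U\subseteq K$ contains a nonempty open $V$ such that $Sf=0$ whenever $f$ vanishes outside $V$.
\end{lemma}

\begin{proof}
Take a continuous $h:K\to[0,1]$ which vanishes outside $U$ and assumes the values $0$ and $1$. It is onto, so the interiors $V_t$ of the sets $h^{-1}(t)$, $0<t\leq1$, are nonempty pairwise disjoint subsets of $U$. If none is as required, there are $f_t$ of norm one, vanishing outside $V_t$, with $Sf_t\neq0$. Infinitely many of the numbers $\|Sf_t\|$ exceed the same positive number, which contradicts weak compactness.
\end{proof}

\begin{proposition}\label{consequences}
Let $K$ be an infinite connected compact almost $P$-space such that all operators on $C(K)$ are weak multiplications. Then $C(K)$ satisfies (1) and (3) of Theorem \ref{main}.
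\end{proposition}

\begin{proof}
Let $T=T_g+S$ with $S$ weakly compact, and hence strictly singular by the Dunford--Pettis property. If $g$ has no zeros, then $T_g$ is invertible and $T$ is Fredholm of index zero \cite[2.c.10]{LT}. Such an operator is invertible as soon as it is injective or has dense range.

If $g$ has a zero, then it vanishes on a nonempty open set $U$, and $T$ is not injective by Lemma \ref{kernel}. Take an infinite closed $F\subseteq U$. The map $x\mapsto S^*\delta_x$ is weak$^*$ continuous with values in a weakly compact set, so it is weakly continuous. If it were injective on $F$, the Eberlein--\v{S}mulian theorem would give a nontrivial convergent sequence in $F$, contrary to Theorem \ref{quoted}. So there are distinct $x,y\in F$ with $(Tf)(x)=(Tf)(y)$ for all $f$, and the range of $T$ is not dense. This proves (1).

If $T$ is a projection, then $T_{g^2-g}$ is weakly compact. Since $K$ has no isolated points, $g^2=g$, so $g$ is constantly $0$ or $1$. Thus $T$ or its complementary projection is strictly singular, and so has finite rank.
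\end{proof}

\section{Colourings instead of prediction principles}

By a \emph{colour} we mean an element of $\omega_1\times\omega_1$. Let $F$ assign a countable subset of $\kappa$ to each finite subset of $\kappa$. A set $P\subseteq\kappa$ is closed under $F$ if $F(a)\subseteq P$ for all finite $a\subseteq P$. A family of countable subsets of $\kappa$ is \emph{stationary} if for every such $F$ it has a member closed under $F$.

\begin{lemma}\label{stationary}
Suppose that $\cf\kappa>\omega$. There are stationary families $\St_i$, $i<\kappa$, and colours $\chi_i(P)$ for $P\in\St_i$, such that
\begin{equation}\label{rigid}
P\in\St_i,\quad P'\in\St_j,\quad P'\subseteq P,\quad \chi_j(P')=\chi_i(P)\quad\Longrightarrow\quad i=j.
\end{equation}
\end{lemma}

\begin{proof}
For each regular uncountable $\lambda\leq\kappa$ fix pairwise disjoint stationary sets $E^\lambda_\xi\subseteq\lambda$, $\xi<\lambda$, of ordinals of cofinality $\omega$ \cite[Chapter 8]{jech}. Note that two sets of ordinals $A'\subseteq A$ of the same order type have the same supremum. We write $\cl$ for the closure under a given $F$.

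If $\kappa$ is regular, let $\St_i$ consist of the countable $P$ with $\sup P\in E^\kappa_i$, and put $\chi_i(P)=(\otp P,0)$. Then \eqref{rigid} holds. Given $F$, take $\delta\in E_i^\kappa$ closed under $F$ and a countable cofinal $C\subseteq\delta$. Then $\cl(C)\in\St_i$.

If $\kappa$ is singular, let $\mu=\cf\kappa$ and fix regular cardinals $\lambda_\zeta>\mu$, $\zeta<\mu$, with supremum $\kappa$. As indices we use the $\kappa$ pairs $i=(\zeta,\xi)$ with $\xi<\lambda_\zeta$. Let $\St_i$ consist of the countable $P$ such that
$$\sup(P\cap\mu)\in E^\mu_\zeta\quad\text{and}\quad\sup(P\cap\lambda_\zeta)\in E^{\lambda_\zeta}_\xi,$$
and put $\chi_i(P)=(\otp(P\cap\mu),\otp(P\cap\lambda_\zeta))$. In \eqref{rigid}, the first component of the colour shows that $i$ and $j$ have the same $\zeta$, and then the second shows that they have the same $\xi$. Given $F$, choose $\delta\in E_\xi^{\lambda_\zeta}$ above $\mu$ with $\cl(\delta)\cap\lambda_\zeta=\delta$, and a countable cofinal $C\subseteq\delta$. Next choose $\delta'\in E^\mu_\zeta$ with $\cl(C\cup\delta')\cap\mu=\delta'$, and a countable cofinal $C'\subseteq\delta'$. Both choices are possible because the equations define closed unbounded sets. Then $\cl(C\cup C')\in\St_i$.
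\end{proof}

Consider a family $(A^\rho_d:\rho\in E,\ d\in D)$ of subsets of $\N$, and call $\rho$ a \emph{row}. The family is \emph{independent on} a closed set $G\subseteq\beta\N$ if for every finite partial function $s$ from $E$ to $D$ the set
$$G_s=\{\U\in G:A^\rho_{s(\rho)}\in\U\text{ for all }\rho\text{ in the domain of }s\}$$
is nonempty. By compactness and Zorn's lemma, $G$ then contains a minimal closed set on which the family is independent.

A local $\pi$-base at a point is a family of nonempty open sets such that every neighbourhood of the point contains one of them. We shall use the theorem of \v{S}apirovski\u{\i} \cite{sapirovskii} that a nonempty compact space which does not map continuously onto $[0,1]^\cc$ has a point with a local $\pi$-base of cardinality less than $\cc$. The next lemma is a standard argument from the same circle of ideas.

\begin{lemma}\label{minimal}
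Let $G$ be a minimal closed set on which $(A_d^\rho)$ is independent. Let $\Phi$ be a continuous map of $G$ onto a compact space, and let $l$ be a point of that space with a local $\pi$-base of cardinality at most $\mu$, where $\mu$ is infinite. Then all but at most $\mu$ rows $\rho$ have the property that each $A^\rho_d$, $d\in D$, belongs to some member of $\Phi^{-1}(l)$.
\end{lemma}

\begin{proof}
For $V$ in the $\pi$-base, the family is not independent on $G\setminus\Phi^{-1}[V]$, so $G_{s_V}\subseteq\Phi^{-1}[V]$ for some finite partial function $s_V$. Let $\rho$ be outside the domains of all the $s_V$, and let $d\in D$. By independence, the compact set $\{\Phi(\U):A^\rho_d\in\U\in G\}$ meets every $V$. Hence it contains $l$.
\end{proof}

Let $e_n$ be the unit vectors of $[-1,1]^\N$, and put
$$H_n=\{te_n:|t|\leq1\},\qquad H=\bigcup_{n\in\N}H_n.$$
In the product topology $H$ is compact, connected and metrizable. A continuous map $f$ from a compact space $K$ to $H$ is the same thing as a pairwise disjoint sequence $(f_n)$ in the unit ball of $C(K)$. The formula
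$$t\longmapsto\Big(\operatorname{sign}(t_n)\max\Big\{0,\ |t_n|-\sum_{m\neq n}2^{n-m}|t_m|\Big\}\Big)_{n\in\N}$$
defines a retraction of $[-1,1]^\N$ onto $H$, so the Tietze theorem holds for maps into $H$.

For a partial function $c$ from $\N$ to $\N$ define $\hat c:H\to H$ by $\hat c(te_n)=te_{c(n)}$ if $c(n)$ is defined, and $\hat c(te_n)=0$ otherwise. This map is continuous on each finite union of the sets $H_n$, though not necessarily on $H$. We say that ultrafilters on $\N$ \emph{agree on} a sequence in a compact space if its limits along them coincide.

\begin{lemma}\label{patterns}
There are partial functions $c_\tau$ from $\N$ to $\N$ and colours $\chi(\tau)$, for $\tau<\cc$, with the following property. Let $\chi^*$ be a colour, let $W$ be a countable set of sequences in $H$, and let $(l_n)$ be a sequence in a compact space $L$ which does not map continuously onto $[0,1]^\cc$. Then there are $\tau$ with $\chi(\tau)=\chi^*$ and ultrafilters $\U_k\ni c_\tau^{-1}(k)$, $k\in\N$, which all agree
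\begin{enumerate}
\item on $(l_n)$ and on every $w\in W$;
\item on $\hat c_\sigma\circ w$, whenever $w\in W$ and $\chi(\sigma)\neq\chi^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ take each colour $\cc$ times. Enumerate all sequences in $H$ as $(w_\xi)_{\xi<\cc}$, and fix $m_\xi:\N\to\N$ with $w_\xi(n)\in H_{m_\xi(n)}$ for all $n$.

We use a version of Kunen's independent matrix \cite{kunen}. Identify $\N$ with the set of pairs $(n,h)$, where $n\in\N$ and $h:\{0,1\}^n\to\{0,1\}^n\times\{0,\dots,n\}$. For $\rho,\eta\in\{0,1\}^\N$ and $k\in\N$ put
$$A^\rho_{\eta,k}=\{(n,h):h(\rho|n)=(\eta|n,k)\},\qquad N^\rho_\eta=\bigcup_{k\in\N}A^\rho_{\eta,k}.$$
The last union is disjoint, and $N^\rho_\eta\cap N^\rho_{\eta'}$ is finite for $\eta\neq\eta'$. The family $(A^\rho_{\eta,k})$, with rows $\rho$, is independent on $\beta\N$. Fix a minimal closed set $G$ on which it is independent, and a point $\mathcal V\in G$.

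By recursion we define the functions $c_\tau$ and increasing sets $M_\tau\subseteq G$ with $|M_\tau|\leq|\tau|+\omega$. We start with $M_0=\{\mathcal V\}$ and take unions at limits. At stage $\tau$ consider the sequences
\begin{equation}\label{list}
w_\xi,\qquad\hat c_\sigma\circ w_\xi,\qquad 1_{c_\sigma^{-1}(j)}\qquad(\xi,\sigma<\tau,\ j\in\N).
\end{equation}
Their limits define a continuous map of $G$ onto a space of weight at most $|\tau|+\omega<\cc$. Apply Lemma \ref{minimal} at the image of each member of $M_\tau$. We get a row $\rho$ such that, for all $\U\in M_\tau$ and all $\eta,k$, some member of $G$ contains $A^\rho_{\eta,k}$ and agrees with $\U$ on the sequences \eqref{list}.

A nonprincipal ultrafilter contains $N^\rho_\eta$ for at most one $\eta$. So we can fix $\eta$ such that $N^\rho_\eta$ belongs to no nonprincipal image ultrafilter $m_\xi(\U)$ with $\xi<\tau$ and $\U\in M_\tau$. Let $c_\tau$ have domain $N^\rho_\eta$ and value $k$ on $A^\rho_{\eta,k}$. For $\U\in M_\tau$ and $k\in\N$ choose $\U^{\tau,k}\in G$ which contains $c_\tau^{-1}(k)$ and agrees with $\U$ on the sequences \eqref{list}. Adding these ultrafilters to $M_\tau$ we obtain $M_{\tau+1}$.

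The construction guarantees that
\begin{equation}\label{commute}
\lim_\U(\hat c_\sigma\circ w_\xi)=\hat c_\sigma\big(\lim_\U w_\xi\big)\qquad\text{for }\xi<\sigma<\cc\text{ and }\U\in M_\sigma.
\end{equation}
Indeed, if $m_\xi(\U)$ is principal, this follows from the continuity of $\hat c_\sigma$ on a single $H_m$. Otherwise $\lim_\U w_\xi=0$, and for $\U$-almost all $n$ the number $m_\xi(n)$ is outside the domain of $c_\sigma$, so both sides vanish.

Now let $\chi^*$, $W$ and $(l_n)$ be given. As $\cf\cc>\omega$, there is $\delta<\cc$ with $W\subseteq\{w_\xi:\xi<\delta\}$. The set $E=\{\tau\geq\delta:\chi(\tau)=\chi^*\}$ has cardinality $\cc$. Let $G'$ be the closed set of ultrafilters which agree with $\mathcal V$ on all $w\in W$ and on all the sequences in (2).

If $\tau\in E$ and $\U\in G'\cap M_\tau$, then $\U^{\tau,k}\in G'$ for every $k$. Indeed, $\U^{\tau,k}$ agrees with $\U$ on each $w\in W$, and on $\hat c_\sigma\circ w$ for $\sigma<\tau$, by its choice. For $\sigma>\tau$ both ultrafilters lie in $M_\sigma$, so they agree on $\hat c_\sigma\circ w$ by \eqref{commute}. The index $\sigma=\tau$ does not occur in (2).

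Given $\tau_1<\dots<\tau_r$ in $E$ and $k_1,\dots,k_r\in\N$, apply the operations $\U\mapsto\U^{\tau_j,k_j}$ successively, starting from $\mathcal V$. The result lies in $G'$ and, because of the last sequences in \eqref{list}, contains all the sets $c_{\tau_j}^{-1}(k_j)$. So the family $(c_\tau^{-1}(k):\tau\in E,\ k\in\N)$ is independent on $G'$. Pass to a minimal closed subset $G''$ on which it is independent, and put $\Phi(\U)=\lim_\U l_n$ for $\U\in G''$. By the Tietze theorem $\Phi[G'']$ does not map onto $[0,1]^\cc$, so it has a point $l$ with a local $\pi$-base of cardinality less than $\cc$. Lemma \ref{minimal} gives $\tau\in E$ and the required ultrafilters $\U_k\in\Phi^{-1}(l)$.
\end{proof}

\section{The construction}

Throughout this section $\kappa=\kappa^\omega$ is infinite, so $\kappa\geq\cc$ and $\cf\kappa>\omega$. We fix a nonempty connected compact space $L$ of weight less than $\kappa$ which does not map continuously onto $[0,1]^\cc$, and put
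$$\Omega=L\times H^\kappa.$$
A point $x\in\Omega$ has coordinates $x_L\in L$ and $x(\alpha)=(x(\alpha)_n)_{n\in\N}\in H$ for $\alpha<\kappa$. For $R\subseteq\kappa$ we write $x|R=(x_L,(x(\alpha))_{\alpha\in R})$; thus the coordinate in $L$ is always retained. For $K\subseteq\Omega$ put $K|R=\{x|R:x\in K\}$. A function \emph{depends on} $R$ if it factors through $x\mapsto x|R$. By the Stone--Weierstrass theorem, every continuous function from a closed subset of $\Omega$ to $\R$ or to $H$ depends on a countable set.

There are $\kappa$ continuous maps from $\Omega$ to $H$. List them as $f^i=(f^i_n)_{n\in\N}$, $i<\kappa$, with each map appearing $\kappa$ times, and fix a countable set $Q_i$ on which $f^i$ depends. Take $\St_i$ and $\chi_i$ from Lemma \ref{stationary}. Passing to stationary subfamilies, we may assume that
$$\{i\}\cup Q_i\subseteq P\quad\text{for every }P\in\St_i.$$
Take also $c_\tau$ and $\chi(\tau)$ from Lemma \ref{patterns}.

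Let $\Sigma$ be the tree of finite sequences in $\kappa\times\{-1,0,1\}$. Infinite sequences will be called \emph{branches}. Fix an injection $\nu:\Sigma\to\kappa$ whose range has complement of cardinality $\kappa$, and call the ordinals $\nu(s)$ \emph{nodes}. For a finite or infinite sequence $s=((\xi_n,r_n))_n$, let $o(s)$ be the set of the ordinals $\xi_n$. For $n$ less than the length of $s$ define $\phi^s_n:\Omega\to[0,1]$ by
$$\phi^s_n(x)=\min\big\{1,\ |x(\nu(s|n))_0-r_n|\big\}.$$
This function is determined by $s|(n+1)$, and it vanishes when $x(\nu(s|n))=r_ne_0$. If $s|n$ is fixed, the three functions corresponding to $r_n=-1,0,1$ add up to the constant $2$.

We consider \emph{tasks} of two kinds, each with a countable \emph{support}.
\begin{itemize}
\item A zero task is an ordinal $i<\kappa$. Its support is $Q_i$.
\item A branch task is a triple $(i,b,\tau)$, where $i<\kappa$, $b$ is a branch with $o(b)\in\St_i$, and $\tau<\cc$ satisfies $\chi(\tau)=\chi_i(o(b))$. Its support is $o(b)\cup\{\nu(b|n):n\in\N\}$.
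\end{itemize}
There are $\kappa$ tasks, and their supports are bounded in $\kappa$. So by recursion we can assign distinct coordinates $\alpha<\kappa$, which are not nodes, to all the tasks, in such a way that the support $D_\alpha$ of the task at $\alpha$ is contained in $\alpha$. If $\alpha$ carries no task, put $D_\alpha=\emptyset$.

\begin{definition}\label{space}
For $I\subseteq\kappa$ let $K_I$ be the set of all $x\in\Omega$ which obey the following rules.
\begin{enumerate}
\item If $\alpha$ carries a zero task $i$ and $f^i(x)\neq0$, then $x(\alpha)=0$.
\item If $\alpha$ carries a branch task $(i,b,\tau)$ with $i\in I$, and $f^i_n(x)\phi^b_n(x)\neq0$ for some $n$, then $x(\alpha)=\hat c_\tau(f^i(x))$.
\end{enumerate}
\end{definition}

Each rule prescribes $x(\alpha)$ continuously on an open set, so $K_I$ is compact. Both the open set and the prescribed value depend on $D_\alpha$.

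Call $R\subseteq\kappa$ \emph{saturated} if $D_\alpha\subseteq R$ for all $\alpha\in R$. Every countable set is contained in a countable saturated set. If $R$ is saturated, then $K_I|R$ consists exactly of the points of $L\times H^R$ which obey the rules at all $\alpha\in R$. Indeed, the missing coordinates of such a point can be filled in increasing order, using the prescribed value whenever there is one.

\begin{lemma}\label{topology}
$K_I$ is a connected almost $P$-space of weight $\kappa$ which maps continuously onto $L\times[0,1]^\kappa$.
\end{lemma}

\begin{proof}
Every ordinal $\alpha\leq\kappa$ is saturated, and $K_I|0=L$. The fibres of the projection of $K_I|(\alpha+1)$ onto $K_I|\alpha$ are points or copies of $H$, so they are connected. At limit ordinals we have inverse limits. By induction all the compact spaces $K_I|\alpha$ are connected.

The set of nodes is saturated and carries no rules, so $K_I$ projects onto $L\times H^{\nu[\Sigma]}$. This gives the required map and the value of the weight.

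A nonempty $G_\delta$ subset of $K_I$ contains a nonempty set of the form $Z=\{x\in K_I:f^i(x)=0\}$. Let $\alpha$ carry the zero task $i$. The open set $\{x\in K_I:x(\alpha)\neq0\}$ is contained in $Z$. It is nonempty, since for $p\in Z$ the point $p|\alpha$ can be extended by any value at $\alpha$.
\end{proof}

Call $P\subseteq\kappa$ \emph{adequate} if it is saturated and, for every $s\in\Sigma$, we have $\nu(s)\in P$ if and only if $o(s)\subseteq P$. Being adequate amounts to being closed under a certain function from finite sets to countable sets. For adequate $P$ put
$$P^+=P\cup\{\alpha:\alpha\text{ carries a branch task }(j,b,\sigma)\text{ with }o(b)\subseteq P\}.$$
If $\alpha\in P^+\setminus P$ carries $(j,b,\sigma)$, then $j\in P$ and $Q_j\subseteq D_\alpha\subseteq P$. In particular $P^+$ is saturated. For $x\in K_I$ define a point $x^P$ by $x^P|P=x|P$ and, for such $\alpha$,
\begin{equation}\label{canonical}
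x^P(\alpha)=\begin{cases}\hat c_\sigma(f^j(x))&\text{if }j\in I,\\ 0&\text{if }j\notin I.\end{cases}
\end{equation}
It obeys the rules, so $x^P\in K_I|P^+$. Note that the value \eqref{canonical} does not involve the branch $b$. The next lemma deals with the coordinates outside $P^+$.

\begin{lemma}\label{lifting}
Let $P$ be adequate and let $R\subseteq\kappa$ be countable. There is a map $\Lambda:K_I|P^+\to K_I$ such that $\Lambda(z)|P^+=z$ for all $z$, and $z\mapsto\Lambda(z)|R$ is continuous. Given a node $\beta\notin P$ and $t\in H$, we may also require that $\Lambda(z)(\beta)=t$ for all $z$.
\end{lemma}

\begin{proof}
We may assume that $R$ is saturated and contains $\beta$, if $\beta$ is given. Let $B$ be the countable set of branches which occur in the tasks at coordinates in $R\setminus P^+$. For $b\in B$ we have $o(b)\not\subseteq P$, so only finitely many nodes $\nu(b|n)$ lie in $P^+$. Distinct branches have only finitely many common nodes. Going through an enumeration of $B$, we can therefore choose $n_b\in\N$ so that the sets $\{\nu(b|n):n\geq n_b\}$, $b\in B$, are pairwise disjoint, miss $P^+$, and do not contain $\beta$.

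Extend $z\in K_I|P^+$ to a point $y$ over $P^+\cup R$ by defining $y(\alpha)$ for $\alpha\in R\setminus P^+$ in increasing order:
\begin{itemize}
\item if $\alpha=\nu(b|n)$, where $b=((\xi_m,r_m))_m\in B$ and $n\geq n_b$, put $y(\alpha)=r_ne_0$;
\item if $\alpha$ carries a branch task $(i,b,\tau)$, put $y(\alpha)=\hat c_\tau\big(\sum_{n<n_b}f^i_n(y)e_n\big)$;
\item put $y(\beta)=t$, and $y(\alpha)=0$ in all other cases.
\end{itemize}
The second clause uses only $y|D_\alpha$, which is already defined. Since $\hat c_\tau$ is continuous on finite unions of the sets $H_n$, induction shows that each $y(\alpha)$ is a continuous function of $z$.

The rules for zero tasks are obeyed. Suppose that $\alpha\in R\setminus P^+$ carries $(i,b,\tau)$ and $f^i_n(y)\phi^b_n(y)\neq0$. Then $n<n_b$ by the first clause, so $y(\alpha)=\hat c_\tau(f^i(y))$ by the second. Hence $y\in K_I|(P^+\cup R)$, and we let $\Lambda(z)$ be any extension of $y$ to a point of $K_I$.
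\end{proof}

Observe that $v\circ\Lambda$ is continuous whenever $v\in C(K_I)$ depends on $R$. Call $I\subseteq\kappa$ \emph{full} if every continuous map from $\Omega$ to $H$ equals $f^i$ for some $i\in I$.

\begin{proposition}\label{doubling}
Let $T:C(K_I)\to C(K_J)$ be an operator.
\begin{itemize}
\item[(a)] If $I=J$ is full, then $T$ is a weak multiplier.
\item[(b)] If $I\setminus J$ is full, then $T$ is weakly compact.
\end{itemize}
\end{proposition}

\begin{proof}
By a \emph{test} we mean a pairwise disjoint sequence $(f_n)$ in the unit ball of $C(K_I)$ together with points $x_n\in K_J$; in case (a) we also require that $f_n(x_n)=0$ for all $n$. Let $\theta\leq\|T\|$ be the supremum of $\limsup_n|(Tf_n)(x_n)|$ over all tests. In both cases we have to prove that $\theta=0$. Suppose that $\theta>0$. Passing to a subsequence and changing signs, we find a test with
$$(Tf_n)(x_n)>\tfrac78\theta\quad\text{for all }n.$$
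In case (a) we may further assume that
\begin{equation}\label{vanish}
f_m(x_n)=0\quad\text{for all }m,n.
\end{equation}
To see this, join $m$ and $n$ by an edge if $f_m(x_n)\neq0$ or $f_n(x_m)\neq0$. For each $n$ at most one $f_m$ is nonzero at $x_n$, so there is no complete subgraph on four vertices. Ramsey's theorem gives an infinite set with no edges.

Extend $(f_n):K_I\to H$ continuously to $\Omega$. The extension is $f^i$ for some $i\in I$, and in case (b) we take $i\notin J$.

\medskip
\noindent{\bf Step 1.} \emph{The choice of a task.}
Since $\St_i$ is stationary, there is an adequate $P\in\St_i$ such that $T(f_n\phi^s_n)$ depends on $P$ whenever $s\in\Sigma$ has length $n+1$ and $o(s)\subseteq P$. Enumerate $P=\{\xi_n:n\in\N\}$. We choose $r_n\in\{-1,0,1\}$ recursively to form a branch $b=((\xi_n,r_n))_n$. At step $n$ the three candidates for $f_n\phi^b_n$ add up to $2f_n$, so we can arrange that
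$$T(f_n\phi^b_n)(x_n)>\tfrac23\cdot\tfrac78\theta=\tfrac7{12}\theta.$$
By the choice of $P$,
\begin{equation}\label{large}
T(f_n\phi^b_n)(y)>\tfrac7{12}\theta\quad\text{whenever }y\in K_J\text{ and }y|P=x_n|P.
\end{equation}
Apply Lemma \ref{patterns} to the colour $\chi_i(P)$, the points $l_n=(x_n)_L$, and the set $W$ of the sequences $(x_n(j))_n$ and $(f^j(x_n))_n$ for $j\in P$. We obtain $\tau$ and ultrafilters $\U_k\ni c_\tau^{-1}(k)$. As $o(b)=P$, the triple $(i,b,\tau)$ is a branch task. Let $\gamma$ be its coordinate. Since $P\subseteq D_\gamma\subseteq\gamma$, we have $\gamma\in P^+\setminus P$.

\medskip
\noindent{\bf Step 2.} \emph{A common limit.}
Put $z_n=x_n^P\in K_J|P^+$, where \eqref{canonical} is used for the space $K_J$. We claim that all the $\U_k$ agree on $(z_n)$. For the coordinate in $L$ and those in $P$ this is Lemma \ref{patterns}(1). Let $\alpha\in P^+\setminus P$ carry $(j,b',\sigma)$, so that $j\in P$.

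If $\chi(\sigma)\neq\chi_i(P)$, then the sequence $(z_n(\alpha))_n$ is either zero or covered by Lemma \ref{patterns}(2). Otherwise $\chi_j(o(b'))=\chi(\sigma)=\chi_i(P)$ and $o(b')\subseteq P$, so $j=i$ by \eqref{rigid}. Then $z_n(\alpha)=0$ for all $n$: in case (a) by \eqref{vanish}, and in case (b) because $i\notin J$. This proves the claim, and shows also that $z_n(\gamma)=0$ for all $n$. Let $z\in K_J|P^+$ be the common limit.

\medskip
\noindent{\bf Step 3.} \emph{A better test.}
Define $g_k\in C(K_I)$ by $g_k(x)=x(\gamma)_k$. These functions are pairwise disjoint and have norm at most one. Take a countable $R$ on which all the $Tg_k$ depend, and let $\Lambda$ be given by Lemma \ref{lifting} for $K_J$. Put $y_n=\Lambda(z_n)$ and $y=\Lambda(z)$. For each $k$ we have
$$\lim_{n\to\U_k}(Tg_k)(y_n)=(Tg_k)(y).$$
By disjointness, $\sum_k|(Tg_k)(y)|\leq\|T\|$. So we can choose $n_k\in c_\tau^{-1}(k)$ such that
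\begin{equation}\label{small}
\lim_{k\to\infty}(Tg_k)(y_{n_k})=0.
\end{equation}
Consider the functions
$$u_k=2f_{n_k}\phi^b_{n_k}-g_k\in C(K_I).$$
At points where $f_{n_k}\phi^b_{n_k}\neq0$, the rule at $\gamma$ gives $g_k=f_{n_k}$, and so $u_k=(2\phi^b_{n_k}-1)g_k$. At all other points $u_k=-g_k$. Thus $|u_k|\leq|g_k|$, and the $u_k$ are pairwise disjoint and of norm at most one. In case (a) we also have $u_k(y_{n_k})=0$, since $y_{n_k}(\gamma)=z_{n_k}(\gamma)=0$. Hence $(u_k)$ and $(y_{n_k})$ form a test. But $y_n|P=x_n|P$, so \eqref{large} and \eqref{small} give
$$\liminf_{k\to\infty}(Tu_k)(y_{n_k})\geq\tfrac76\theta,$$
contradicting the definition of $\theta$.
\end{proof}

\begin{proposition}\label{extension}
If $I$ is full, then every operator on $C(K_I)$ is a weak multiplication.
\end{proposition}

\begin{proof}
By Proposition \ref{doubling} and Theorem \ref{quoted}, it suffices to show that every bounded continuous $u:K_I\setminus\{p\}\to\R$ has a limit at $p$. Otherwise there are reals $s_0<s_1$ such that $p$ is in the closure of both $A_0=\{u\leq s_0\}$ and $A_1=\{u\geq s_1\}$. Each $A_\varepsilon$ is a $G_\delta$ subset of $K_I$ with closure $A_\varepsilon\cup\{p\}$. Moreover, every $G_\delta$ set containing $p$ meets $A_\varepsilon$. If not, $p$ would be a nonisolated $G_\delta$ point of the compact space $A_\varepsilon\cup\{p\}$, hence the limit of a nontrivial sequence, contrary to Theorem \ref{quoted}.

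Fix a base $\mathcal B$ of open neighbourhoods of $p_L$ in $L$ with $|\mathcal B|<\kappa$. For $V\in\mathcal B$, finite $a\subseteq\kappa$ and $\varepsilon\in\{0,1\}$ we can thus choose $x=x_{V,a,\varepsilon}\in A_\varepsilon$ such that
$$x_L\in V,\qquad x(j)=p(j)\ \text{ and }\ f^j(x)=f^j(p)\quad\text{for all }j\in a.$$
Choose also a countable set $R_{V,a,\varepsilon}$ such that every $y\in K_I$ with $y|R_{V,a,\varepsilon}=x|R_{V,a,\varepsilon}$ lies in $A_\varepsilon$. There is an adequate $P$ of cardinality at most $|\mathcal B|+\omega$ which contains $R_{V,a,\varepsilon}$ whenever $a\subseteq P$. For each $\varepsilon$ consider the net $(x_{V,a,\varepsilon}^P)$, indexed by $V\in\mathcal B$ and finite $a\subseteq P$. It converges to $p^P$: the coordinate in $L$ converges, and by \eqref{canonical} each of the other coordinates is eventually equal to that of $p^P$.

As $|P|<\kappa$, there is a node $\beta\notin P$. Pick $t\in H$ with $t_0\neq p(\beta)_0$ and define
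$$v(x)=u(x)\,\frac{x(\beta)_0-p(\beta)_0}{t_0-p(\beta)_0}\quad\text{for }x\neq p,\qquad v(p)=0.$$
Since $u$ is bounded, $v\in C(K_I)$. Apply Lemma \ref{lifting} to $P$, $\beta$, $t$ and a countable set on which $v$ depends. The resulting map $\Lambda$ omits the value $p$, and $u\circ\Lambda=v\circ\Lambda$ is continuous. By the choice of $P$ we have $\Lambda(x^P_{V,a,\varepsilon})\in A_\varepsilon$ for $a\subseteq P$. Passing to the limit along the two nets gives $u(\Lambda(p^P))\leq s_0$ and $u(\Lambda(p^P))\geq s_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be the dual ball of $Y$ with the weak$^*$ topology. It is compact, connected and of weight less than $\kappa$. The space $Y$ contains no copy of $\ell_1(\cc)$, because a surjection from such a copy onto the injective space $\ell_\infty$ would extend to $Y$. Talagrand \cite{talagrand} proved that if $\cf\lambda>\omega$ and the dual ball of a Banach space maps continuously onto $[0,1]^\lambda$, then the space contains $\ell_1(\lambda)$. So $L$ does not map onto $[0,1]^\cc$, and the construction applies.

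Let $I$ be full and $K=K_I$. Lemma \ref{topology} gives the topological properties of $K$ and also (4), since $Y$ embeds isometrically into $C(L)$. Proposition \ref{extension} gives (2), and Proposition \ref{consequences} gives (1) and (3).

Finally, split $\kappa$ into pairwise disjoint full sets $I_{\xi,\varepsilon}$, where $\xi<\kappa$ and $\varepsilon\in\{0,1\}$. For $h\in\{0,1\}^\kappa$ put $I(h)=\bigcup_{\xi<\kappa}I_{\xi,h(\xi)}$. If $h\neq h'$, then $I(h)\setminus I(h')$ is full. So every operator from $C(K_{I(h)})$ to $C(K_{I(h')})$ is weakly compact by Proposition \ref{doubling}(b), and is not injective by Lemma \ref{kernel}.
\end{proof}

\section{Eigenspaces}

Each operator on the space of Avil\'es and Koszmider has a large invariant subspace \cite[Section 5]{AK}. On the present spaces it has a large eigenspace, although the scalars are real.

\begin{proposition}
If $I$ is full, then every operator $T$ on $C(K_I)$ has an eigenspace of density $\kappa$. In particular, if $T$ is not a multiple of the identity, then it has a nontrivial closed hyperinvariant subspace.
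\end{proposition}

\begin{proof}
Write $T=T_g+S$ with $S$ weakly compact, and let $t$ be any value of $g$. The set $g^{-1}(t)$ has nonempty interior, so Lemma \ref{kernel} gives a nonempty open $V$ such that $Tf=tf$ whenever $f$ vanishes outside $V$. Take $p\in V$ and a countable saturated $R$ such that $Z=\{x\in K_I:x|R=p|R\}$ is contained in $V$. The nodes outside $R$ take arbitrary values on $Z$, so $Z$ has weight $\kappa$. Every member of $C(Z)$ extends to a continuous function vanishing outside $V$. Thus restriction maps the eigenspace of $t$ onto $C(Z)$, and this eigenspace has density $\kappa$.
\end{proof}

\end{document}
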